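\documentclass[12pt,onecolumn]{IEEEtran}
\usepackage{amssymb,amsmath,amsfonts}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}

\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{On the List Size Provable by Semidefinite Programming}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Binary codes of rate $1-h(p)-\eps$ can be list decoded from a fraction $p$ of
errors with lists of size $O(1/\eps)$. Whether a list size polynomial in $1/\eps$
is necessary is a long-standing question. It is shown that the semidefinite
programming (SDP) method cannot prove such a bound: even at a level exponential
in the block length, the Lasserre hierarchy has feasible solutions of rate
$1-h(p)-\eps$ and list size $O(\log^2(1/\eps))$. This order is optimal, so the
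best rate bound that the hierarchy gives for list size $L$ is
$1-h(p)-2^{-\Theta(\sqrt L)}$. The optimal list size of genuine codes is not
determined here.
\end{abstract}
\begin{IEEEkeywords}
List decoding, semidefinite programming, Lasserre hierarchy, Kolmogorov complexity
\end{IEEEkeywords}

\section{Introduction}

A binary code of length $n$ is \emph{$(p,L)$-list decodable} if no Hamming ball
of radius $pn$ contains more than $L$ of its words. Let $M(n,p,L)$ denote the
largest size of such a code. The part of a code that lies in a ball is, up to
translation, a bounded weight code. Bachoc, Chandar, Cohen, Sol\'e and
Tchamkerten \cite{BCCST} used the SDP method \cite{S} to improve the Johnson
bound on its size, and Bachoc and Z\'emor \cite{BZ} applied the method to list
decoding radii. The general form of the method is the Lasserre, or sum of
squares, hierarchy \cite{Las,Lau}. It produces upper bounds
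$\vartheta_k(n,p,L)$, $k=1,2,\dots$, which decrease to $M(n,p,L)$.

As $L$ grows, the exponential growth rate of $M(n,p,L)$ tends to the capacity
$1-h(p)$, and the central question is how fast. Random codes reach the rate
$1-h(p)-\eps$ with $L=O(1/\eps)$ \cite{ZP,E}, while Blinovsky \cite{Bl} proved in
1986 that $L=\Omega(\log(1/\eps))$ is necessary. Linear programming improves his
rate bound for some parameters \cite{ABL,P}. Guruswami and Vadhan \cite{GV} asked
whether $L=\Omega(1/\eps)$. For the stronger notion of average-radius list
decoding, Guruswami and Narayanan \cite{GN} obtained $\Omega(\eps^{-1/2})$, and
Zhang and Shangguan \cite{ZS} recently reached the optimal $\Omega(1/\eps)$ with
the help of positive definite functions. They ask whether $\Omega(\eps^{-\alpha})$
holds for ordinary list decoding, for some $\alpha>0$.

Our main result is that the SDP method cannot prove this for any $\alpha>0$. Up
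to a level $k$ exponential in $n$, the hierarchy does not exclude codes of rate
$1-h(p)-\eps$ and list size $O(\log^2(1/\eps))$ (Theorem~\ref{main}). We then
check that this order cannot be lowered (Theorem~\ref{conv}), which determines
the strength of the method on the list size problem (Corollary~\ref{rate}). The
closest earlier results that we know of concern the minimum distance and
Delsarte's linear program, whose optimum was bounded from below by Samorodnitsky
\cite{Sam} and determined asymptotically by Salmon \cite{Sal}. Our result does not
settle the question of \cite{GV,ZS} for genuine codes. It shows that a positive
answer has no sum of squares proof of subexponential degree.

Section~\ref{prelim} defines the hierarchy and gives two volume estimates.
Section~\ref{asy} states the theorems and reduces the main one to the existence
of certain expanding families inside a random code. These families are built in
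Section~\ref{cons}. Section~\ref{upper} proves the matching upper bound on
$\vartheta_k$, and Section~\ref{concl} discusses what is left open.

\section{Elementary bounds}\label{prelim}

Let $H_n=\{0,1\}^n$, and let $B(y,w)$ be the set of words at distance at most $w$
from $y$, for $w$ real. Logarithms are binary and $h$ is the binary entropy. We fix
$p\in(0,1/2)$ throughout, and put
$$\kappa=h'(p)=\log\frac{1-p}{p},\qquad \beta=-\log\big(2\sqrt{p(1-p)}\big),
\qquad \lambda=\log\frac e\eps .$$
Both $\kappa$ and $\beta$ are positive.

To each $x\in H_n$ attach a variable $X_x$ subject to $X_x^2=X_x$, and write
$X_A=\prod_{x\in A}X_x$. A \emph{pseudo-code of level $k$} is a linear form $\pE$
on the polynomials of degree at most $2k$ such that
\begin{enumerate}
\item $\pE\,1=1$, and $\pE\,X_A\ge0$ for all $A$ with $|A|\le 2k$;
\item $\pE\,f^2\ge0$ for all $f$ of degree at most $k$;
\item $\pE\,X_A=0$ whenever more than $L$ words of $A$ lie in a ball of radius $pn$.
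\end{enumerate}
We define $\vartheta_k(n,p,L)$ as the maximum of $\pE\sum_xX_x$ over these forms.
Evaluation at the indicator vector of a $(p,L)$-list decodable code is a
pseudo-code of every level, hence
$$M(n,p,L)\le\vartheta_{k+1}(n,p,L)\le\vartheta_k(n,p,L).$$
Averaging over the isometries of $H_n$ preserves 1)--3), so symmetry reduction
does not change these values.

The construction uses two facts on the geometry of $H_n$.

\begin{prop}\label{vol}
For all $y,y'\in H_n$, $d\ge\eps n$ and $w\ge0$,
\begin{align}
|B(y,d)|&\le 2^{\lambda d},\label{ball}\\
|B(y,pn+w)\cap B(y',pn+w)|&\le 2^{h(p)n+\kappa w-\beta d(y,y')}.\label{lens}
\end{align}
\end{prop}
\begin{IEEEproof}
We have $|B(y,d)|\le\eps^{-d}(1+\eps)^n\le(e/\eps)^d$. Next, let
$P_y(x)=p^{d(x,y)}(1-p)^{n-d(x,y)}$. The function $\sqrt{P_yP_{y'}}$ is at least
$2^{-h(p)n-\kappa w}$ on the intersection, and its sum over $H_n$ is
$2^{-\beta d(y,y')}$.
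\end{IEEEproof}

\section{Asymptotics}\label{asy}

From now on $\eps>0$ is small enough in terms of $p$, and $n$ is large enough in
terms of $p$ and $\eps$. The letters $c,C$ denote positive constants depending
only on $p$.

\begin{thm}\label{main}
There are $c,C$ such that, if $L\ge C\log^2(1/\eps)$ and
$k\le2^{c\eps n/\log(1/\eps)}$, then
$$\vartheta_k(n,p,L)\ge2^{(1-h(p)-\eps)n}.$$
\end{thm}

The next statement shows that the list size in Theorem~\ref{main} is best
possible up to the constant.

\begin{thm}\label{conv}
There are $c,C$ such that, if $L\le c\log^2(1/\eps)$ and $k\ge C\log^2(1/\eps)$,
then
$$\vartheta_k(n,p,L)<2^{(1-h(p)-\eps)n}.$$
\end{thm}

\begin{cor}\label{rate}
There are $c,C$ with the following property. Let $L$ be fixed and large enough,
and let $k=k(n)\to\infty$ with $\log k=o(n)$. Then, for all large $n$,
$$1-h(p)-2^{-c\sqrt L}\le\frac1n\log\vartheta_k(n,p,L)\le1-h(p)-2^{-C\sqrt L}.$$
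\end{cor}
\begin{IEEEproof}[Proof of Corollary~\ref{rate}]
Apply each theorem with the value of $\eps$ for which its condition on $L$ is an
equality.
\end{IEEEproof}

Theorem~\ref{main} rests on the following combinatorial statement, proved in
Section~\ref{cons}.

\begin{prop}\label{fam}
There are integers $t$, $L_0$, $Q$ independent of $n$, with $t$ even,
$4\le t\le C\lambda$ and $L_0\le C\lambda^2$, for which the following holds. There
exist a code $V\subseteq H_n$ with $|V|\ge2^{(1-h(p)-2\eps)n-4}$ and families
$\EE_1,\dots,\EE_Q$ of $t$-subsets of $V$ such that
\begin{enumerate}
\item[(i)] every set of $L_0$ words of $V$ lying in a ball of radius $pn$ contains
a member of some $\EE_i$;
\item[(ii)] for $f\le s:=\lfloor2^{\eps n/t}\rfloor$, any $f$ members of the same
$\EE_i$ cover at least $3tf/4$ words.
\end{enumerate}
\end{prop}

We impose a parity equation on each member. The passage from expansion to a
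linear form is that of Grigoriev \cite{Gr} and Schoenebeck \cite{Sch}, and we
recall it in full.

\begin{IEEEproof}[Proof of Theorem~\ref{main}]
Let $\EE$ be the family of the sets $e\times\{i\}\subseteq V\times\{1,\dots,Q\}$
with $e\in\EE_i$. For $F\subseteq\EE$, let $\partial F$ be the symmetric difference
of the members of $F$. It contains every point covered exactly once, so (ii) gives
\begin{equation}\label{bdry}
|\partial F|\ge2\Big|\bigcup F\Big|-t|F|\ge\frac t2|F|\ge|F|\qquad
\text{for }|F|\le s.
\end{equation}
Let $D=\lfloor s/2\rfloor$. Take variables $\sigma_{x,i}$ with $\sigma_{x,i}^2=1$,
and write $\sigma_S$ for their product over a set $S$. For $|S|\le D$ put
$$\pE\,\sigma_S=\begin{cases}(-1)^{|F|}&\text{if }S=\partial F\text{ with }|F|\le D,\\
0&\text{if there is no such }F.\end{cases}$$
By \eqref{bdry}, applied to $F\triangle F'$, the set $F$ is unique.

Call two sets $S,S'$ of size at most $D/2$ equivalent if
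$\pE\,\sigma_{S\triangle S'}\ne0$. Suppose that $S\triangle S'=\partial F$ and
$S'\triangle S''=\partial F'$ with $|F|,|F'|\le D$. Then \eqref{bdry} gives
$|F\triangle F'|\le|S\triangle S''|\le D$. So the relation is transitive and the
signs multiply. The matrix $(\pE\,\sigma_S\sigma_{S'})$ is therefore block
diagonal, with blocks of the form $vv^T$. Hence $\pE f^2\ge0$ for every polynomial
$f$ of degree at most $D/2$ in the $\sigma_{x,i}$. In the same way, \eqref{bdry}
applied to $F\triangle\{e\}$ shows that
\begin{equation}\label{flip}
\pE\,\sigma_{S\triangle e}=-\pE\,\sigma_S\qquad
\text{for }e\in\EE\text{ and }|S|,|S\triangle e|\le D.
\end{equation}

Now substitute $X_x=\prod_{i=1}^Q\frac{1+\sigma_{x,i}}2$ for $x\in V$, and $X_x=0$
for $x\notin V$. Assume that $4kQ\le D$. Conditions 1) and 2) hold, because
$X_A=X_A^2$. For $A\subseteq V$,
$$\pE\,X_A=2^{-Q|A|}\sum_{S\subseteq A\times\{1,\dots,Q\}}\pE\,\sigma_S .$$
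If $L\ge L_0$ and more than $L$ words of $A$ lie in a ball of radius $pn$, then
$A\times\{1,\dots,Q\}$ contains some $e\in\EE$ by (i). The terms then cancel in
pairs by \eqref{flip}, which proves condition 3).

If $A=\{x\}$, only $S=\emptyset$ contributes. Indeed, if $0<|F|\le D$, then
\eqref{bdry} applied within one family shows that $\partial F$ has at least
$t/2\ge2$ points with the same index $i$. We conclude that
$$\vartheta_k(n,p,L)\ge2^{-Q}|V|\ge2^{(1-h(p)-3\eps)n}$$
for $L\ge L_0$ and $k\le2^{\eps n/(2t)}$. Replacing $\eps$ by $\eps/3$ gives the
theorem.
\end{IEEEproof}

\noindent\emph{Remark:} Proposition~\ref{fam} also has a meaning without
pseudo-codes: every subset $V'\subseteq V$ with $|V'|<s$ is a union of $2^Q$ codes
that are $(p,L_0)$-list decodable. Indeed, by (ii) fewer than $s$ members of $\EE_i$
lie in $V'$, and by \eqref{bdry} their indicator vectors are linearly independent
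modulo $2$. So there are signs $\sigma_{x,i}$ whose product is $-1$ on each of
them. Group the words of $V'$ by their vector of signs. As $t$ is even, no group
contains a member of any $\EE_i$.

\section{Construction}\label{cons}

We prove Proposition~\ref{fam}. The code $V$ is random. We sort the codewords in a
ball into $O(\lambda)$ layers, according to the number of bits saved in describing
them when the center is known. A set of $O(\lambda)$ words from one layer locates
the center approximately. If such sets overlapped too much, their words would have
a shorter description than their layer allows, and this yields the expansion.

Choose $a\ge1$ and then $b=2^g\ge8$, with $g$ an integer, depending only on $p$ and
such that
\begin{equation}\label{ab}
\beta a\ge4\kappa+2,\qquad \beta(b/4-2a)\ge\kappa(a+2)+3.
\end{equation}
Put
$$\tau=\lfloor2\lambda/\beta\rfloor+1,\qquad
\Delta=\lceil\max\{2\tau,\,4\lambda(a+b)\}\rceil,\qquad t=4(4g+5)\Delta .$$
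Thus $t\le C\lambda$. In this section the constants in $O(1)$ and $O(\log n)$
depend only on $p$ and $\eps$.

\subsection{Cores}

Let $K(\cdot\mid\cdot)$ be the plain Kolmogorov complexity, a set of words being
encoded as a list in lexicographic order. We use the following standard facts
\cite{LV}. Fewer than $2^\ell$ objects have complexity less than the integer
$\ell$. If $u,v,w$ have length $O(n)$, then the Kolmogorov--Levin theorem gives
\begin{equation}\label{KL}
K(u,v\mid w)=K(u\mid w)+K(v\mid u,w)+O(\log n).
\end{equation}
The upper bound on $K(u,v\mid w)$ in \eqref{KL} holds for $v$ of any length.

Let $m=\lceil h(p)n+2\eps n\rceil$, and put each word in $V$ independently with
probability $2^{-m-2}$. The expected number of nonempty sets $U\subseteq V$ with
$K(U)<m|U|$ is at most $\sum_{u\ge1}4^{-u}=1/3$. We can therefore fix $V$ with
$|V|\ge2^{n-m-3}$ and
\begin{equation}\label{rand}
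K(U)\ge m|U|\qquad\text{for all }U\subseteq V.
\end{equation}

For $y\in H_n$ and $\theta\ge\eps n/2$, define the \emph{core} $W_\theta(y)$ as a
subset $U\subseteq V$ minimizing
$$K(U\mid y)-(m-\theta)|U|,$$
ties being broken arbitrarily. This is an analogue of the closures used by Shelah
and Spencer \cite{SS} and by Hrushovski \cite{H}.

\begin{prop}\label{core}
Let $W=W_\theta(y)$.
\begin{enumerate}
\item $|W|\le3/\eps$, and $W=\emptyset$ if $\theta\ge2n$.
\item For every $U\subseteq V\setminus W$,
\begin{equation}\label{closed}
K(U\mid W,y)\ge(m-\theta)|U|-O(\log n).
\end{equation}
\item $V\cap B(y,pn)\subseteq W_{\eps n}(y)$.
\item $W_{2\theta}(y)\subseteq W$. Moreover, if $d\ge\eps n$ and $d(y,y')\le d$, then
$$|W_{2\theta}(y')\setminus W|\le2\lambda d/\theta .$$
\end{enumerate}
\end{prop}
\begin{IEEEproof}
Comparing $W$ with the empty set gives $K(W\mid y)\le(m-\theta)|W|+O(1)$, while
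\eqref{rand} gives $K(W\mid y)\ge m|W|-n-O(\log n)$. So $\theta|W|\le n+O(\log n)$,
and 1) follows. Comparing $W$ with $W\cup U$ gives 2). A word of $B(y,pn)$ is
described from $y$ in $h(p)n+O(\log n)$ bits, so 2) implies 3).

For 4), let $W'=W_{2\theta}(y')$ and $U=W'\setminus W$. Comparing $W'$ with
$W'\cap W$ gives
$$K(W'\mid y')\le K(W'\cap W\mid y')+(m-2\theta)|U|.$$
By 1), a subset of a given core is specified by $O(1)$ bits. Hence \eqref{KL} yields
$K(U\mid W'\cap W,y')\le(m-2\theta)|U|+O(\log n)$, and then
$$K(U\mid W,y)\le K(y'\mid y)+(m-2\theta)|U|+O(\log n).$$
With \eqref{closed} we obtain $\theta|U|\le K(y'\mid y)+O(\log n)$. If $y'=y$, this
forces $U=\emptyset$. In general, $K(y'\mid y)\le\lambda d+O(\log n)$ by
\eqref{ball}.
\end{IEEEproof}

For $r\ge\eps n$, we say that a word $x\in V$ is \emph{$r$-free at $z$} if
$$d(x,z)\le pn+2r\qquad\text{and}\qquad x\notin W_r(z).$$
A few free words suffice to locate $z$.

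\begin{prop}\label{rigid}
If $B(z',pn+2r)$ contains $\tau$ words that are $r$-free at $z$, then $d(z,z')<ar$.
\end{prop}
\begin{IEEEproof}
Let $U$ be the set of these words, and suppose that $d=d(z,z')\ge ar$. Describe $z'$
from $z$, and then each word of $U$ by its index in the intersection of the two
balls. Proposition~\ref{vol} gives
$$K(U\mid z)\le\lambda d+\tau\big(h(p)n+2\kappa r-\beta d\big)+O(\log n).$$
Comparing with \eqref{closed} for $\theta=r$, we get
$\tau(\beta d-(2\kappa+1)r)\le\lambda d$. By \eqref{ab} the left side is at least
$\tau\beta d/2>\lambda d$, a contradiction.
\end{IEEEproof}

\subsection{Sparsity at one scale}

\begin{prop}\label{one}
Let $r\ge\eps n$. Let $G$ be a loopless multigraph with vertices in $H_n$ and edges
labeled by words of $V$, using at most $2^{\eps n/(5\tau)}$ different labels. Say
that a vertex \emph{carries} the labels of its edges. Assume that
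\begin{enumerate}
\item the edges at a vertex $z$ have distinct labels, all $r$-free at $z$;
\item adjacent vertices are at distance at most $br$;
\item distinct vertices carrying a common label are at distance at least $br/4$.
\end{enumerate}
Then the number of edges of $G$ is at most $\Delta$ times the number of its
non-isolated vertices.
\end{prop}
\begin{IEEEproof}
Otherwise, deleting vertices of degree less than $\Delta$ one at a time does not
exhaust the edges. Since the hypotheses pass to subgraphs, we may assume that $G$ is
connected and has minimum degree at least $\Delta$. Order its vertices
$z_0,z_1,\dots$ so that each $z_i$ with $i\ge1$ has an earlier neighbor. Let
$W=W_r(z_0)$, and let $U$ be the set of labels outside $W$. It contains the labels
carried by $z_0$, so it is nonempty. We shall describe $U$ from $(W,z_0)$ in fewer
bits than \eqref{closed} allows.

Every label is carried by at least two vertices. We call the earliest two its
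\emph{first} and \emph{second} vertices. Call $z_i$ \emph{old} if it carries $\tau$
labels each of which lies in $W$ or has its second vertex before $z_i$. Call it
\emph{new} otherwise; in particular $z_0$ is new. A new vertex is the first or second
vertex of at least $\Delta-\tau\ge\Delta/2$ labels of $U$. Hence there are at most
$4|U|/\Delta$ new vertices.

For a new vertex put $\hat z_i=z_i$. For an old vertex, fix $\tau$ labels as in the
definition, and let $\hat z_i$ be the lexicographically first word within distance
$pn+2r$ of all of them. By Proposition~\ref{rigid}, $d(\hat z_i,z_i)\le ar$ in both
cases.

The description is a list of items. For $i=1,2,\dots$ we list $z_i$ if it is new, and
then the labels of $U$ whose second vertex is $z_i$. There are at most $2|U|$ items.
To refer to a point $\hat z_j$ we use at most $\tau$ indices into the list formed by
$W$, $z_0$ and the earlier items: the index of $z_j$ if it is new, and the indices of
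its $\tau$ chosen labels if it is old. The items are encoded as follows.
\begin{itemize}
\item For a new vertex $z_i$, refer to $\hat z_j$, where $z_j$ is an earlier neighbor.
Then give the index of $z_i$ in $B(\hat z_j,(a+b)r)$. By \eqref{ball} this index takes
$\lambda(a+b)r$ bits. The total over all new vertices is at most $r|U|$, by the choice
of $\Delta$.
\item For a label with first and second vertices $z_j$ and $z_i$, refer to $\hat z_j$
and $\hat z_i$. Then give its index in the intersection of the balls of radius
$pn+(a+2)r$ around these two points. Their distance is at least $(b/4-2a)r$, so by
\eqref{lens} and \eqref{ab} this index takes at most $h(p)n-3r$ bits.
\end{itemize}
In both cases the order of the list ensures that the references point only to $W$,
$z_0$ or earlier items. The references, type flags and rounding cost at most
$2\tau\cdot\eps n/(5\tau)+O(1)$ bits per item, hence at most $r|U|$ bits in all. The
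integer radii and field lengths take $O(\log n)$ bits. Therefore
$$K(U\mid W,z_0)\le(h(p)n-r)|U|+O(\log n).$$
As $m\ge h(p)n+2\eps n$ and $U\ne\emptyset$, this contradicts \eqref{closed}.
\end{IEEEproof}

\subsection{Expansion}

Centers that share a word may be at very different distances from one another. We
treat all these distances together by means of nested nets, as in \cite{HM}. This
avoids losing a factor equal to the number of scales.

\begin{prop}\label{exp}
Let $r\ge\eps n$ and $f\le2^{\eps n/t}$. Let $y_1,\dots,y_f$ be words at pairwise
distance at least $br$. For each $j$, let $e_j$ be a set of $t$ words that are
$r$-free at $y_j$. Then $|e_1\cup\dots\cup e_f|\ge3tf/4$.
\end{prop}
\begin{IEEEproof}
Put $r_i=2^ir$ and $N_0=\{y_1,\dots,y_f\}$. For $i\ge1$, let $N_i$ be a maximal subset
of $N_{i-1}$ with pairwise distances at least $r_i$. Give each point of
$N_{i-1}\setminus N_i$ a parent in $N_i$ at distance less than $r_i$. The points of
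$N_i$ are their own parents.

For every $j$ and every $x\in e_j$, place a token marked $x$ at $y_j$. We move and
delete tokens in stages, and maintain the following property after stage $i$:
\begin{quote}
each token sits at a point of $N_i$ at which its mark is $r_i$-free, and tokens with
the same mark are at distance at least $br_i$.
\end{quote}
This holds for $i=0$. Stage $i\ge1$ has three steps.

First, move each token to the parent of its position. Its distance to its mark is now
at most $pn+2r_{i-1}+r_i=pn+2r_i$. Tokens with the same mark remain at distance at
least $br_i/2-2r_i\ge br_i/4$.

Second, delete each token whose mark belongs to $W_{r_i}(z')$, where $z'$ is its new
position. If the token came from $z$, its mark lies in
$W_{r_i}(z')\setminus W_{r_{i-1}}(z)$. By part 4) of Proposition~\ref{core}, this set
is empty if $z'=z$, and has at most $4\lambda$ elements otherwise. Each point leaves
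the nets at most once. So over all stages this step deletes at most
$4\lambda f\le\Delta f$ tokens.

Third, as long as two tokens with the same mark are at distance less than $br_i$,
delete both, and join their positions by an edge labeled with that mark. This restores
the property. The resulting multigraph $G_i$ has at most $tf\le2^{\eps n/(5\tau)}$
labels and satisfies the hypotheses of Proposition~\ref{one} with $r_i$ in place of
$r$.

The points of $N_{i+g+1}$ are at pairwise distance at least $2br_i$. In $G_i$ they are
therefore non-adjacent, and no two of them have a common neighbor. It follows that
$G_i$ has at most $2|N_i\setminus N_{i+g+1}|$ non-isolated vertices. The sum of these
bounds over $i$ is at most $2(g+1)f$. By Proposition~\ref{one}, the third step deletes
at most $4(g+1)\Delta f$ tokens in all.

Once $br_i>n$, at most one token with each mark is left. Thus
$$tf\le|e_1\cup\dots\cup e_f|+(4g+5)\Delta f=|e_1\cup\dots\cup e_f|+tf/4,$$
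as required.
\end{IEEEproof}

\subsection{Selection of the families}

\begin{IEEEproof}[Proof of Proposition~\ref{fam}]
Let $\theta_j=2^j\eps n$, $J=\lceil\log(2/\eps)\rceil$ and $L_0=2tJ$. By parts 1) and
3) of Proposition~\ref{core}, the set $V\cap B(y,pn)$ is the union of the $J$ layers
$$\Lambda_j(y)=\big(B(y,pn)\cap W_{\theta_j}(y)\big)\setminus W_{2\theta_j}(y),
\qquad 0\le j<J.$$
Every word of $\Lambda_j(y)$ is $2\theta_j$-free at $y$.

A \emph{$j$-block} is a set of $2t$ words contained in $\Lambda_j(y)$ for some $y$. We
fix one such $y$ and call it the center of the block. Let $\mathcal P_j$ be a maximal
family of $j$-blocks any two of which share fewer than $t$ words. Any $L_0$ words of $V$
in a ball of radius $pn$ contain a $j$-block for some $j$. By maximality they contain
$t$ words of a block of $\mathcal P_j$.

Fix $z\in H_n$, and consider the blocks of $\mathcal P_j$ whose centers are within
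distance $2b\theta_j$ of $z$. By part 4) of Proposition~\ref{core}, each has at most
$8b\lambda\le t$ words outside $W_{\theta_j/2}(z)$, hence at least $t$ words inside.
Their intersections with this core are thus distinct, and there are at most
$2^{3/\eps}$ such blocks. By greedy coloring, $\mathcal P_j$ splits into at most
$2^{3/\eps}$ classes, in each of which the centers are at pairwise distance more than
$2b\theta_j$.

Number the $t$-subsets of every block from $1$ to $\binom{2t}t$. For each $j$, each
class of $\mathcal P_j$ and each number, form the family of the $t$-subsets with that
number in the blocks of that class. Adding empty families if necessary, we have
$Q=\lceil J2^{3/\eps}4^t\rceil$ families. They satisfy (i) by the above, and (ii) by
Proposition~\ref{exp} with $r=2\theta_j$.
\end{IEEEproof}

\section{A matching upper bound from semidefinite programming}\label{upper}

The logarithmic bound of \cite{Bl,GN} can be obtained by moving the center of a
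slightly enlarged ball towards $\Theta(\log(1/\eps))$ codewords. To prove
Theorem~\ref{conv} we repeat this move at $\Theta(\log(1/\eps))$ decreasing scales,
using only inequalities that are valid for pseudo-codes. In this section the constants
in $O(\cdot)$ and $\Theta(\cdot)$ depend only on $p$.

Let $\pE$ be a pseudo-code. If $\pE X_A>0$, put $\pE_Af=\pE(X_Af)/\pE X_A$. When the
level is large enough, $\pE_A$ is nonnegative on the product of a monomial and a square,
since monomials are idempotent. The \emph{$A$-mass} of a set $S$ of words is
$\mu=\pE_AZ$, where $Z=\sum_{x\in S}X_x$. Suppose that $\mu>0$. As
$\pE_AZ^i(Z-u)^2\ge0$ for all real $u$, the moments $\mu_i=\pE_AZ^i$ are log-convex, so
\begin{equation}\label{mom}
\mu_{i+1}\ge\mu\,\mu_i .
\end{equation}
An \emph{$\ell$-sample} from $S$ is a tuple $(x_1,\dots,x_\ell)\in S^\ell$ drawn with
probability $\pE_A(X_{x_1}\cdots X_{x_\ell})/\mu_\ell$. Two given entries coincide with
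probability $\mu_{\ell-1}/\mu_\ell\le1/\mu$. The same bound holds for the event that a
given entry equals a given word of $A$. So the entries are distinct and outside $A$,
except with probability at most $\ell(\ell+|A|)/\mu$.

\begin{IEEEproof}[Proof of Theorem~\ref{conv}]
Put
$$\eta=\eps^{1/4},\qquad j=\Big\lfloor\frac{\log\eta}{\log p}\Big\rfloor,\qquad
\gamma_i=\eta^3\Big(\frac p2\Big)^i,\qquad
u_i=\Big\lceil\frac{(\gamma_i-\gamma_{i+1})n}{1-2p}\Big\rceil .$$
Let $\nu$ be the largest integer with $\gamma_\nu\ge\eta^{7/2}$. Then
$j\nu=\Theta(\log^2(1/\eps))$. Suppose that $L<j\nu$, and that some pseudo-code of level
$k\ge3j\nu$ has value at least $2^{(1-h(p)-\eps)n}$. This level suffices for all the
polynomials below.

We construct sets $\emptyset=A_0\subset A_1\subset\dots\subset A_\nu$ and words
$y_0,\dots,y_\nu$, with $|A_i|=ij$ and $\pE X_{A_i}>0$, such that the $A_i$-mass of
$B(y_i,(p+\gamma_i)n)$ is at least
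\begin{equation}\label{mass}
2^{(\kappa\gamma_i-\eps_i)n},\qquad\text{where }\eps_0=O(\eps),\quad
\eps_{i+1}=\eps_i+O(\eta\gamma_i).
\end{equation}
Then $\eps_i=O(\eta^4)$, so all these masses are exponentially large. For $i=0$, average
over $y_0$ and use $h(p+\gamma_0)-h(p)=\kappa\gamma_0-O(\eta^6)$.

Let $A=A_i$ and $y=y_i$ be given, with $i<\nu$. The $A$-mass of $B(y,pn)$ is bounded
independently of $n$, as otherwise an $(L+1)$-sample would contradict condition 3) of the
definition. Hence the $A$-mass $\mu$ of $S=B(y,(p+\gamma_i)n)\setminus B(y,pn)$ is at
least half of \eqref{mass}.

Let $R(x)$ be the set of coordinates where $x$ differs from $y$. For a coordinate $l$,
let $Z_l$ be the sum of the $X_x$ with $x\in S$ and $l\in R(x)$. The polynomial
$\sum_lZ_l-pnZ$ has nonnegative coefficients. Moreover, for an integer $v\ge0$,
$$n\sum_lZ_l^{v+1}-\sum_lZ_l\sum_lZ_l^v=\frac12\sum_{l,l'}(Z_l-Z_{l'})(Z_l^v-Z_{l'}^v)$$
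is a sum of products of monomials and squares. Therefore
$$\pE_A\Big(Z^{j-v}\sum_lZ_l^{v+1}\Big)\ge p\,\pE_A\Big(Z^{j-v+1}\sum_lZ_l^v\Big)
\qquad(0\le v\le j).$$
Take a $(j+1)$-sample $(x_1,\dots,x_j,x)$ from $S$, and let
$I=R(x_1)\cap\dots\cap R(x_j)$. The last inequalities give
$\mathbb E|I\cap R(x)|\ge p\,\mathbb E|I|$ and $\mathbb E|I|\ge p^jn\ge\eta n$. So the
event
\begin{equation}\label{good}
|I\cap R(x)|-(p-\eta)|I|\ge\eta^2n/2
\end{equation}
has probability at least $\eta^2/2$. With probability at least $\eta^2/4$, it holds and
$x_1,\dots,x_j$ are distinct and outside $A$. By \eqref{mom} and averaging, we can fix such
$x_1,\dots,x_j$ so that $A_{i+1}=A\cup\{x_1,\dots,x_j\}$ satisfies $\pE X_{A_{i+1}}>0$, and
the words $x\in S$ obeying \eqref{good} have $A_{i+1}$-mass at least $\eta^2\mu/4$.

By \eqref{good}, $|I|\ge\eta^2n/2$, so $u_i/|I|=O(\eta)$. Let $T$ be a uniformly random
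$u_i$-subset of $I$, and obtain $y_{i+1}$ by flipping the coordinates of $y$ in $T$. If $x$
obeys \eqref{good}, then $I\cap R(x)$ contains a set of $\lceil(p-\eta)|I|\rceil$
coordinates. When $T$ is drawn one element at a time, each draw falls in this set with
conditional probability $p+O(\eta)$. Hence $|T\cap R(x)|\ge(1-p)u_i$ with probability at
least
$$\big(2^{h(p)}p^{1-p}(1-p)^p\big)^{u_i}2^{-O(\eta u_i)}
=2^{-\kappa(\gamma_i-\gamma_{i+1})n-O(\eta\gamma_in)} .$$
In that case $d(x,y_{i+1})\le(p+\gamma_i)n-(1-2p)u_i\le(p+\gamma_{i+1})n$. Some choice of
$T$ thus gives \eqref{mass} for $i+1$, and the construction is complete.

Since $T\subseteq I$, a word of $A_{i+1}\setminus A_i$ is within $(p+\gamma_i)n-u_i$ of
$y_{i+1}$. Its distance to $y_\nu$ is therefore at most
$$(p+\gamma_i)n-u_i+\sum_{i<i'<\nu}u_{i'}\le pn+\gamma_in\Big(1-\frac{1-p}{1-2p}\Big)+\nu<pn .$$
So $A_\nu$ consists of $j\nu>L$ words of $B(y_\nu,pn)$, and yet $\pE X_{A_\nu}>0$. This
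contradicts condition 3).
\end{IEEEproof}

\section{Concluding remarks}\label{concl}

At gap $\eps$ to capacity, the Lasserre hierarchy certifies a list size of order
$\log^2(1/\eps)$ and no more, at all levels from a constant up to
$2^{c\eps n/\log(1/\eps)}$. Consequently, for large $L$, either binary list decodable codes
exist that are exponentially larger than random codes, or the hierarchy overestimates
$M(n,p,L)$ by an exponential factor at every subexponential level. We do not know which
alternative holds.

The construction does not apply to average-radius list decoding, in agreement with
\cite{ZS}. There a forbidden list may consist mostly of words slightly outside
$B(y,pn)$, and part 3) of Proposition~\ref{core} says nothing about such words. Apart from
the triangle inequality, Section~\ref{cons} uses the Hamming metric only through
Proposition~\ref{vol}, and it would be natural to try it on other error models. Another
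open problem is to find the constant in the exponent of Corollary~\ref{rate}, if it exists.

\end{document}
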